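# Surgery over spectra and the classification of highly connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify closed $(k-1)$-connected $n$-manifolds with $5\le n\le 4k-3$ in terms of stable homotopy theory. The invariants are a finite spectrum, a real K-theory class on it, one bordism class and, in odd dimensions, a secondary invariant of Eells–Kuiper type. We determine which invariants occur and which of their isomorphisms are induced by diffeomorphisms. This is one case of a surgery theory whose target is a parametrised spectrum. It applies to all closed manifolds of dimension at least 5, uses their normal type only up to a quarter of the dimension, and has its obstructions in Wall's groups.

We also compute the mapping class group, relative to a disc, of every 2-connected 7-manifold as an iterated extension of explicit groups. Its homologically trivial subgroup is non-abelian whenever $b_3\ge2$, which answers a question of Crowley and Nordström.

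## 1. Introduction

All manifolds are smooth and compact, and $k\ge 2$ is an integer. A spectrum or chain complex is *$j$-connective* if its homotopy or homology vanishes in degrees below $j$.

### 1.1. Background

Wall's programme [W1, W3] concerns manifolds whose homology is concentrated in the middle one or two degrees. Its exceptional dimensions 5 and 7 were settled by Barden [Ba] and, completing work of Wilkens and Crowley, by Crowley and Nordström [CN]. These theorems attach an algebraic object to a manifold, say which objects occur, and decide which isomorphisms come from diffeomorphisms.

When the homology spreads over more degrees, the results we know of concern special classes, such as simply connected 6-manifolds [Zh] or thickenings [W2]. Burklund, Hahn and Senger [BHS] name as a goal a general classification in the metastable range, which is roughly $n<3k$.

There are two general methods. Classical surgery [W4] presupposes an unstable homotopy classification. Kreck's modified surgery [K2] requires instead an $[n/2]$-connected map to a reference space, and its obstructions lie in monoids. These have been analysed in particular settings, for example by Kreck [K3] and Nagy [Na].

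Mapping class groups of highly connected even-dimensional manifolds were described by Kreck [K1]. In odd dimensions there are results for products of spheres [Le, Sa] and for certain 5-manifolds [Ji]. For 2-connected 7-manifolds, [CN] finds the action on cohomology. It leaves open what the kernel is, and whether it is abelian [CN, Remark 6.2].

### 1.2. The classification

Let $X$ be a finite $k$-connective spectrum and $\nu\colon X\to bso$ a map of spectra. Then $Y=\Omega^\infty X$ carries the stable bundle $\Omega^\infty\nu$. Write $\Omega_n(Y)$ for the bordism group of normal maps to $Y$.

The counit $\Sigma^\infty Y\to X$ gives a chain map $c\colon C(Y)\to \mathbb Z\oplus C(X)$. We call $q\in\Omega_n(Y)$ *nonsingular* if $c\circ(q\cap-)\circ c^*$ is a chain equivalence. An isomorphism of triples $(X,\nu,q)$ is an equivalence of spectra over $bso$ preserving $q$.

A closed oriented $(k-1)$-connected manifold $M$ has a nonsingular triple. Take $X=\Sigma^\infty M$, let $\nu$ be adjoint to the normal Gauss map, and let $q$ be the class of $M\to\Omega^\infty\Sigma^\infty M$.

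**Theorem 1.1 (Smooth classification).** *Let $5\le n\le4k-3$.*

1. *A nonsingular triple has an obstruction $\sigma\in L_n(\mathbb Z)$, which vanishes if and only if the triple is isomorphic to that of a closed $(k-1)$-connected $n$-manifold. In particular every nonsingular triple occurs when $n$ is odd.*
2. *If $n$ is even, every isomorphism between the triples of $M_0$ and $M_1$ is induced by a diffeomorphism.*
3. *If $n$ is odd, every such isomorphism is induced by a diffeomorphism $M_0\sharp\Sigma\cong M_1$ with $\Sigma\in bP_{n+1}$. For $n\equiv3\bmod4$, one can take $\Sigma=S^n$ if and only if some bordism over $Y$ from $M_0$ to $M_1$ has signature zero.*

The signature in part 3, taken modulo signatures of closed manifolds over $Y$, plays the part of the generalised Eells–Kuiper invariant of [CN]. The range is optimal to within one dimension (Remark 3.4).

### 1.3. Elaboration of the classification

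Let $B$ be a connected space with a stable vector bundle $\xi$ and finitely presented fundamental group $\pi$. Write $L_j=L^h_j(\mathbb Z[\pi],w_1\xi)$. A *$k$-smoothing* is a closed manifold with a $k$-connected normal map to $B$. Every closed connected manifold is a $k$-smoothing in its normal $(k-1)$-type.

Section 2 defines *nonsingular models* $(E,q)$ over $B$. Here $E$ is a parametrised spectrum and $q$ is a bordism class over an associated space $Y_E$. Each $k$-smoothing has such a model. A *realisation* of $(E,q)$ is a $k$-smoothing together with an isomorphism from its model to $(E,q)$.

**Theorem 1.2 (Classification over a normal type).** *Let $(E,q)$ be a nonsingular model of dimension $n$, with $5\le n\le 4k-3$.*

1. *There is an obstruction $\sigma(E,q)\in L_n$ which vanishes if and only if a realisation exists.*
2. *Two realisations have a difference $\theta(M_0,M_1)$ in a quotient $L_{n+1}/I(E,q)$. It vanishes if and only if they are $h$-cobordant over $B$, compatibly with the given isomorphisms. For fixed $M_0$, every value occurs.*

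For example, this describes all closed 5-manifolds over their normal 1-types, and all closed manifolds of dimensions 6 to 9 over their normal 2-types.

The same data control automorphisms. For a $k$-smoothing $M$, Section 4 defines groups $\mathcal H_i(M)$. When $M$ is simply connected, $\mathcal H_1(M)$ is the mapping class group of $M$ as a manifold over $B$.

**Theorem 1.3 (Automorphisms).** *Let $M$ be a $k$-smoothing of dimension $n\ge5$ with model $(E,q)$. For $i\ge1$ and $n+i\le4k-3$ there are exact sequences*
$$L_{n+i+1}\to\mathcal S_i\to\Omega_{n+i}(Y_E)\to L_{n+i},$$
$$\pi_i\operatorname{Aut}(E)\to\mathcal S_i\to\mathcal H_i(M)\to\pi_{i-1}\operatorname{Aut}(E).$$

When $k$ is just over half the dimension, the spectrum can be eliminated.

**Theorem 1.4.** *Let $M$ be a simply connected $2j$-smoothing of dimension $4j-1\ge7$. The mapping torus defines an isomorphism*
$$\mathcal H_1(M)\cong\{x\in\Omega_{4j}(B):\operatorname{sign}x=0\}.$$

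### 1.4. Mapping class groups in dimension 7

Let $M$ be a closed 2-connected 7-manifold, with $G=H^4(M)\cong H_3(M)$ and torsion subgroup $T\subset G$. Let $p\in2G$ be the spin characteristic class. Let $d$ be the divisibility of $p$ in $G/T$, with $d=0$ if $p$ is torsion. Choose $\kappa\in G$ with $p-d\kappa\in T$.

Set $A=H_4(B\mathrm{Spin},M)$, and let $t\in A$ be the image of the generator of $H_4(B\mathrm{Spin})$. Then $t$ generates a copy of $\mathbb Z/d$, and $A/\langle t\rangle=G$. Let $I\subset\mathbb F_2[A]$ be the augmentation ideal, and define
$$J(A,t)=I\big/\big(I^3+\operatorname{span}\{[a]-[t-a]:a\in A\}\big),$$
$$\mathcal L=\{(\delta,P)\in\operatorname{Hom}(G/T,\mathbb Z/d)\times224\mathbb Z:\ P\equiv d(d+2)\,\delta(\kappa)\bmod 2d^2\}.$$

Let $\Gamma(M)=\pi_0\mathrm{Diff}(M,D^7)$, and let $\mathcal T(M)$ be the subgroup acting trivially on cohomology. By [CN, Proposition 6.1], $\Gamma(M)/\mathcal T(M)$ is the automorphism group of the mod 28 distillation of $M$. It remains to find $\mathcal T(M)$.

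**Theorem 1.5.** *For every closed 2-connected 7-manifold there is an exact sequence*
$$0\to J(A,t)\to\mathcal T(M)\to\mathcal L\to0.$$
*The group $\Gamma(M)$ conjugates $J(A,t)$ through its action on $A$. An element over $(\delta,P)$ acts on $A$ by $a\mapsto a+\delta(a)t$.*

The oriented mapping class group of the closed manifold is $\Gamma(M)/\langle\omega\rangle$. Here $\omega\in J(A,t)$ is the twist about $\partial D^7$.

**Corollary 1.6.**

1. *The map $\Theta_8\to\Gamma(M)$ is injective if and only if $p\in4G$.*
2. *If $b_3(M)=0$ then $\mathcal T(M)$ is an elementary abelian 2-group.*
3. *If $b_3(M)\ge2$, or if $b_3(M)=1$ and $d=0$, then $\mathcal T(M)/\langle\omega\rangle$ is non-abelian.*

### 1.5. An overview of the proofs and some remarks on surgery

For a $k$-connective spectrum, the counit $\Sigma^\infty\Omega^\infty X\to X$ is $2k$-connected. So below dimension $4k$, the middle-dimensional classes that obstruct a map to $X$ from being an equivalence are carried by spheres. Attaching cells along them produces a Poincaré complex, and Wall's theory finishes the argument.

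Comparing manifolds through a common reference space is Kreck's method. Once $Y_E$ has been written down, our uniqueness statement is close to what [K2] gives. Algebraic targets for surgery go back to Ranicki and to Weiss [We]. What we add is the choice of $Y_E$, together with the fact that chain-level duality and a single Wall obstruction characterise the models that occur. No manifold or unstable homotopy type has to be known in advance.

Theorems 1.1–1.3 are reductions to stable homotopy theory, not lists of manifolds. In Theorem 1.5 we determine the action on $J(A,t)$, but not the remaining extension classes. We also do not decide in general when $\omega$ vanishes.

### 1.6. Organisation

Section 2 defines the invariants. Section 3 proves Theorems 1.1 and 1.2, and Section 4 proves Theorems 1.3 and 1.4. Section 5 treats 2-connected 7-manifolds and gives examples.

## 2. Invariants

We first fix notation for parametrised spectra, then recall what we need about the counit, and finally define models.

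### 2.1. Spectra over $B$

Put $\Lambda=\mathbb Z[\pi]$. A spectrum over $B$ is a local system of spectra $F=(F_b)$, and $\otimes$ denotes the fibrewise smash product; see [MS]. A map $Z\to B$ with homotopy fibres $Z_b$ defines $E_Z=(\Sigma^\infty Z_{b+})$. We write $\mathbb S=E_B$.

The homology of the universal cover of $B$ with coefficients in $F$ is computed by a $\Lambda$-chain complex $C(F)$. For $F=E_Z$ this is the chain complex $C(Z)$ of the induced cover of $Z$. By the Hurewicz theorem, a bounded below $F$ is fibrewise $j$-connective exactly when $C(F)$ is $j$-connective.

Let $\mathbf T(F)=\operatorname{hocolim}_B(F\otimes S^\xi)$, with $\xi$ of virtual dimension 0, and put $\Omega_j(F)=\pi_j\mathbf T(F)$. Then $\Omega_j(E_Z)$ is the normal bordism group $\Omega_j(Z)$. For a closed $n$-manifold $M$ with a normal map to $B$, Atiyah duality is the equivalence
$$\operatorname{Map}(E_M,F)\simeq\Sigma^{-n}\mathbf T(E_M\otimes F),\qquad g\mapsto(1\otimes g)\Delta_*[M].\tag{2.1}$$

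### 2.2. The counit

For a spectrum $X$, let $\Phi(X)$ be the fibre of $\Sigma^\infty\Omega^\infty X\to X$, and let $D_jX=(X^{\wedge j})_{h\Sigma_j}$. The Goodwillie tower of $\Sigma^\infty\Omega^\infty$ has layers $D_jX$ [Go, AK]. We use two consequences for $k$-connective $X$.

* **(G1)** There is a natural map $\Phi(X)\to D_2X$ with $3k$-connective fibre. In particular $\Phi(X)$ is $2k$-connective.
* **(G2)** Under this map, the addition of $\Omega^\infty X$ induces the projection $X\wedge X\to D_2X$. The reduced diagonal induces the transfer $D_2X\to X\wedge X$.

### 2.3. Models

**Definition 2.1.** An *augmented spectrum* is a spectrum $E$ over $B$ with a map $\varepsilon\colon E\to\mathbb S$, such that the fibre $\bar E$ of $\varepsilon$ is $k$-connective and $C(E)$ is equivalent to a finite free complex. We let $Y_E\to B$ be the fibrewise homotopy fibre of $\Omega^\infty\varepsilon$ over the point $1$.

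The fibres of $Y_E\to B$ are torsors under $\Omega^\infty\bar E_b$, so they are $(k-1)$-connected. Maps $Z\to Y_E$ over $B$ are adjoint to maps $E_Z\to E$ over $\mathbb S$. By (G1), the counit $E_{Y_E}\to E$ has $2k$-connective fibre. It induces a chain map $c\colon C(Y_E)\to C(E)$. We write $\operatorname{Aut}(E)$ for the space of self-equivalences of $E$ over $\mathbb S$.

**Definition 2.2.** A *model* of dimension $n$ is an augmented spectrum $E$ with a class $q\in\Omega_n(Y_E)$. Let $[q]$ be its homology class, twisted by $w_1\xi$. The model is *nonsingular* if
$$c\circ([q]\cap-)\circ c^*\colon C(E)^{n-*}\to C(E)$$
is a chain equivalence. An isomorphism of models is an equivalence over $\mathbb S$ preserving $q$.

The model of a $k$-smoothing $M$ consists of $E_M$ and the class of the unit $u\colon M\to Y_{E_M}$. It is nonsingular by Poincaré duality. A realisation of $(E,q)$ is the same as a normal map $M\to Y_E$ which represents $q$, is an isomorphism on $\pi_1$, and has adjoint an equivalence.

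**Remark 2.3.** Apply the Goodwillie tower fibrewise. For $j<4k$ it assembles $\Omega_j(Y_E)$ from $\Omega_*(B)$, $\Omega_*(\bar E)$, $\Omega_*(D_2\bar E)$ and $\Omega_*(D_3\bar E)$. The last term is absent for $j<3k$. Thus $q$ may be regarded as a cubic form, and in the metastable range as a quadratic one.

## 3. The classification

In §3.1 we attach cells to make a chain map an equivalence. In §3.2 we use this to convert manifolds over $Y_E$ into classical surgery problems, and in §3.3 we deduce the classification.

Fix $E$ and put $Y=Y_E$. Nothing in this section requires the bundle on $Y$ to be pulled back from $B$, and we allow any stable bundle on $Y$. For a map $Z\to Y$, let $K(Z)$ be the fibre of $C(Z)\to C(E)$.

### 3.1. Attaching cells

**Lemma 3.1.** *Let $Z$ be a finite connected complex, and let $Z\to Y$ be an isomorphism on $\pi_1$.*

1. *If $K(Z)$ is $j$-connective, with $2\le j\le2k-1$, then $\pi_{j+1}(Y,Z)\to H_jK(Z)$ is onto.*
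2. *Suppose $K(Z)$ is equivalent to a finite free complex in degrees $2,\dots,2k-1$. Then finitely many cells can be attached to $Z$, over $Y$, to give a complex $P$ with $\pi_1P=\pi$ and $E_P\simeq E$.*

*Proof.* The cone of $C(Y)\to C(E)$ has no homology in degrees at most $2k$. Hence $H_i(Y,Z;\Lambda)\to H_{i-1}K(Z)$ is bijective for $i\le2k-1$ and onto for $i=2k$. Part 1 follows from the relative Hurewicz theorem.

For part 2, let $K_j$ be the lowest nonzero module of the free complex. By part 1, the classes of its basis elements lift to $\pi_{j+1}(Y,Z)$. Attaching $(j+1)$-cells along these lifts replaces $K(Z)$ by the cone of $K_j[j]\to K(Z)$. This cone is equivalent to the free complex with $K_j$ deleted. After finitely many steps $K(P)\simeq0$, and so $E_P\to E$ is an equivalence. ∎

### 3.2. Poincaré approximation

**Proposition 3.2.** *Let $(E,q)$ be nonsingular of dimension $n$. Let $i\ge0$, and suppose $5\le m=n+i\le4k-2$. Let*
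$$(W,\partial W)\to(Y\times D^i,Y\times S^{i-1})$$
*be a normal map of an $m$-manifold taking $[W]$ to $[q]\times[D^i]$. Assume that its restriction to the boundary factors through a degree one normal map $\partial W\to P'$ to a finite Poincaré complex, such that:*

* *$\partial W\to P'$ is bijective on $\pi_0$ and on $\pi_1$ of each component;*
* *$C(P')\to C(E)\otimes C(S^{i-1})$ is an equivalence.*

*Then, after surgeries in the interior of $W$, the map factors through a degree one normal map $(W,\partial W)\to(P,P')$ to a finite Poincaré pair, with $\pi_1W=\pi_1P=\pi$ and $E_P\simeq E$.*

*Proof.* By surgery, make $W$ connected with $\pi_1W=\pi$. Consider
$$c_W\colon C(W)\to C(E),\qquad c'_W\colon C(W,\partial W)\to C(E)\otimes C(D^i,S^{i-1}).$$
By naturality of cap products, the composites $c_W([W]\cap-)c_W'^{\,*}$ and $c_W'([W]\cap-)c_W^*$ are both the duality map of $q$, up to sign and suspension. They are therefore equivalences. The first shows that $c_W$ is split onto, so $K(W)$ is 2-connective. The second, with Lefschetz duality, gives
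$$\operatorname{fib}(c'_W)\simeq\operatorname{cone}(c_W^*)=K(W)^{m-*}.\tag{3.1}$$

Suppose $K(W)$ is $j$-connective with $j<[m/2]$. Then $H_jK(W)$ is finitely generated. By Lemma 3.1(1), its generators lift to $\pi_{j+1}(Y,W)$, and surgery on these lifts kills it [W4, Chapter 1]. We may thus assume that $K(W)$ is $[m/2]$-connective.

Put $Z=P'\cup_{\partial W}W$. Then $\pi_1Z=\pi$, and the assumption on $C(P')$ gives $K(Z)\simeq\operatorname{fib}(c'_W)$. This complex is finite. It is 2-connective because $H_2(W;\Lambda)\to H_2C(E)$ is onto. By (3.1), its cohomology with any coefficients vanishes above degree $\lceil m/2\rceil\le2k-1$. It is therefore equivalent to a finite free complex in degrees $2,\dots,2k-1$.

Let $P\supset Z$ be given by Lemma 3.1(2), and let $[P]$ be the image of $[W]$. Under the equivalences $C(P)\simeq C(E)$ and $C(P,P')\simeq\Sigma^iC(E)$, cap product with $[P]$ is the duality map of $q$. So $(P,P')$ is a Poincaré pair. Pulling the bundle back along $P\to Y$ makes $W\to P$ a degree one normal map. ∎

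**Corollary 3.3.** *Suppose that $m\le4k-3$ and $P'=\partial W$. Then the surgery obstruction of $W\to P$ in $L_m$ depends only on the bordism class of $W\to Y$ relative to the boundary.*

*Proof.* Let $V$ be a bordism between $W_0$ and $W_1$, which have approximations $P_0$ and $P_1$. Apply Proposition 3.2 to $V$, with $i+1$ in place of $i$ and with boundary complex $P_0\cup_{P'}P_1$. The normal map $\partial V\to P_0\cup_{P'}P_1$ then bounds a degree one normal map over $\pi$. So its obstruction in $L_m$ vanishes, and this obstruction is the difference of the two in question. ∎

### 3.3. The proofs of the classification theorems

*Proof of Theorem 1.2.* Represent $q$ by a closed manifold and apply Proposition 3.2 with $i=0$. Define $\sigma(E,q)$ to be the surgery obstruction; it is well defined by Corollary 3.3. If it vanishes, surgery gives a manifold homotopy equivalent to $P$, and this is a realisation. Conversely, a realisation is its own approximation, and then the obstruction is zero.

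Now let $M_0$ and $M_1$ be realisations. They are bordant over $Y$. Proposition 3.2 with $i=1$ turns a bordism into a degree one normal map
$$(W;M_0,M_1)\to(P;M_0,M_1)$$
over $Y$, with $E_P\simeq E$. Both inclusions $M_j\to P$ are isomorphisms on $\pi_1$ and on $\Lambda$-homology, so they are homotopy equivalences.

Let $\theta(M_0,M_1)\subset L_{n+1}$ be the set of obstructions of all such maps. Obstructions add under gluing and change sign under reversal. Hence $I(E,q)=\theta(M_0,M_0)$ is a subgroup independent of $M_0$, and $\theta(M_0,M_1)$ is one of its cosets.

If the coset contains zero, surgery gives an $h$-cobordism over $Y$. By adjunction, this is an $h$-cobordism over $B$ compatible with the isomorphisms. Conversely, such an $h$-cobordism is its own approximation. Finally, Wall's realisation theorem [W4, Theorems 5.8 and 6.5] produces every element of $L_{n+1}$ from a normal map to $M_0\times[0,1]$ whose far end is a homotopy equivalence. That end is again a realisation. ∎

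*Proof of Theorem 1.1.* Take $B$ to be a point and $E=\mathbb S\vee X$, and give $Y=\Omega^\infty X$ the bundle $\Omega^\infty\nu$. Since all spaces involved are simply connected, basepoints can be ignored. The preceding proof gives part 1.

An isomorphism of triples exhibits $M_0$ and $M_1$ as two realisations of one triple. For $n$ even, $L_{n+1}(\mathbb Z)=0$, and the $h$-cobordism theorem gives part 2. For $n$ odd, the obstruction of a bordism can be cancelled by boundary connected sum with a parallelisable manifold bounded by a homotopy sphere. When $n\equiv3\bmod4$, the obstruction is $\operatorname{sign}(W)/8$, because $P$ has zero intersection form. This gives part 3. ∎

**Remark 3.4.** For $n=4k-2$ the triple still determines the diffeomorphism type. Indeed, $M\to Y$ is $(2k-1)$-connected by Freudenthal's theorem, so [K2, Theorem D] applies. For $n=4k-1$ it cannot do so in general. A triple is determined up to finite ambiguity by the cohomology ring and the Pontrjagin classes, whereas in this dimension the Bianchi–Massey tensor [CN2] is a further invariant of infinite order.

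## 4. Automorphisms

In §4.1 we establish the exact sequences of Theorem 1.3. In §4.2 we evaluate them in the setting of Theorem 1.4. Throughout, $M$ is a $k$-smoothing, $E=E_M$ and $Y=Y_E$.

### 4.1. The exact sequences

For $i\ge1$, a *filling* is a manifold $W$ over $B$ whose boundary is $\partial(M\times D^i)$, such that $M\times\{*\}\to W$ is a homotopy equivalence. Let $\mathcal H_i(M)$ be the group of fillings up to $h$-cobordism over $B$ relative to the boundary. The group law is gluing along a hemisphere. Define $\mathcal S_i$ in the same way, using fillings equipped with a lift to $Y$ that equals $u\circ\mathrm{pr}_M$ on the boundary.

If $M$ is simply connected, the $h$-cobordism theorem and Cerf's theorem [Ce] identify $\mathcal H_1(M)$ with the mapping class group of $M$ over $B$.

*Proof of Theorem 1.3.* A filling has a lift to $Y$ extending $u$ on $M\times\{*\}$, unique up to contractible choice. By adjunction, its restriction to the boundary is a based map $S^{i-1}\to\operatorname{Aut}(E)$. This map is null-homotopic exactly when the filling comes from $\mathcal S_i$. Two null-homotopies differ by an element of $\pi_i\operatorname{Aut}(E)$. This proves exactness of the second sequence.

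For the first sequence, send a lifted filling $W$ to the class of $W\cup-(M\times D^i)$. Send a closed manifold $N\to Y$ to the obstruction of $(M\times D^i)\sqcup N$ given by Corollary 3.3. This is additive under gluing. It vanishes exactly when that manifold is bordant, relative to its boundary, to a lifted filling. So the sequence is exact at $\Omega_{n+i}(Y)$.

Wall realisation on $M\times D^i$ defines the map $L_{n+i+1}\to\mathcal S_i$, and its image dies in $\Omega_{n+i}(Y)$. Conversely, let $W$ be bordant to $M\times D^i$. Since $n+i+1\le4k-2$, Proposition 3.2 turns the bordism into a surgery problem, with some obstruction $x$. Glue it to the reverse of the Wall realisation of $x$. The result has zero obstruction, so $W$ is $h$-cobordant to the image of $x$. ∎

### 4.2. Mapping tori

Now let $B$ be simply connected, let $k=2j\ge4$, and let $n=2k-1$. Put $\mathcal E=\operatorname{Map}_B(M,Y)$. Let $\mathcal Q$ be the homotopy fibre over $[M]$ of
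$$\Omega^{\infty+n}\mathbf T(E_Y)\to\Omega^{\infty+n}\mathbf T(\mathbb S).$$
Pushing forward the fundamental class defines a map $o\colon\mathcal E\to\mathcal Q$.

**Lemma 4.1.** *The map $o$ is bijective on $\pi_0$, and onto on $\pi_1$ at the basepoint $u$.*

*Proof.* Define $\mathcal Q_1$ like $\mathcal Q$, with $E$ in place of $E_Y$. The space $\mathcal E$ is a torsor under $\Omega^\infty\operatorname{Map}(E,\bar E)$. By (2.1), the composite $\mathcal E\to\mathcal Q_1$ is $\Omega^{\infty+n}$ of
$$\varepsilon\otimes1\colon\mathbf T(E\otimes\bar E)\to\mathbf T(\bar E).$$
The fibre $\mathbf T(\bar E\otimes\bar E)$ is $2k$-connective, and so is the fibre of $\mathbf T(E_Y)\to\mathbf T(E)$. Since $n=2k-1$, both $\mathcal E\to\mathcal Q_1$ and $\mathcal Q\to\mathcal Q_1$ are bijective on $\pi_0$ and onto on $\pi_1$.

Put $H=\pi_k\bar E_b$. By (G1) and (G2), the kernel of $\pi_1\mathcal Q\to\pi_1\mathcal Q_1$ is generated by the product classes $ab$, for $a,b\in H$. The class $ab$ is represented by the map $S^k\times S^k\to Y$ given by adding $a$ and $b$ in a fibre. It remains to show that each $ab$ lies in the image of $\pi_1\mathcal E$.

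Let $F=\Sigma^kE_{\mathrm{pt}}$ be a single $k$-cell over $B$, so that $b$ is a map $F\to\bar E$. The fibrewise suspension spectrum of $Y\times_B\Omega^\infty F$ splits as $E_Y\oplus\widetilde K$, where
$$\widetilde K=E_Y\otimes\Sigma^\infty\Omega^\infty F.$$
The counits give a map $\widetilde K\to E\otimes F$. By (G1), $\Omega_{2k}$ of its fibre is $\Omega_{2k}(D_2F)\cong\mathbb Z$. By (G2), the reduced diagonal of $\Omega^\infty F$ maps this group to $\Omega_{2k}(F\otimes F)\cong\mathbb Z$ with degree $\pm2$, because $k$ is even. Hence a class in $\Omega_{2k}(\widetilde K)$ is determined by its images in $\Omega_{2k}(E\otimes F)$ and $\Omega_{2k}(F\otimes F)$.

Let $z\in\Omega_{2k}(\widetilde K)$ be the product of $a$ with the bottom cell of $F$. Its image in $\Omega_{2k}(E\otimes F)$ corresponds under (2.1) to a loop of maps $g\colon M\to\Omega^\infty F$. Let $z'\in\Omega_{2k}(\widetilde K)$ be the class of
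$$(u,g)\colon M\times S^1\to Y\times_B\Omega^\infty F.$$
By construction, $z$ and $z'$ agree in $\Omega_{2k}(E\otimes F)$. Both vanish in $\Omega_{2k}(F\otimes F)$, since in each case the coordinate in $\Omega^\infty F$ factors through a suspension. So $z=z'$.

The map $(y,f)\mapsto y+b(f)$ takes $z$ to $ab$, and takes $z'$ to the image under $o$ of the loop $u+bg$. It lies over $B$, and $\widetilde K\to\mathbb S$ is canonically null, so this equality holds in $\pi_1\mathcal Q$. ∎

*Proof of Theorem 1.4.* The map in question is $W\mapsto[W\cup-(M\times[0,1])]$. Its values are mapping tori, so they have signature zero.

Suppose that $W$ maps to zero. Lift $W$ to $Y$, starting from $u$ at one end, and call the lift at the other end $u'$. Together with a null-bordism over $B$, this gives a path in $\mathcal Q$ from $o(u)$ to $o(u')$. By Lemma 4.1, the path is homotopic to the image of a path in $\mathcal E$. Use the latter to change the lift at the far end back to $u$. We obtain an element of $\mathcal S_1$ over $W$ whose class in $\Omega_{2k}(Y)$ is zero. Since $L_{2k+1}(\mathbb Z)=0$, Theorem 1.3 shows that $W$ is trivial.

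Conversely, let $N\to B$ be a closed $2k$-manifold of signature zero. By surgery on $(M\times[0,1])\sqcup N$, obtain a cobordism $W$ with $W\to B$ $k$-connected. Up to homotopy, $W$ is obtained from its first end by attaching $k$-cells. The fibres of $Y\to B$ are $(k-1)$-connected, so $u$ extends over $W$.

At the other end this extension is adjoint to an endomorphism of $E$ that preserves $q$. By nonsingularity, the endomorphism is onto on the finitely generated homology of $E$, so it is an equivalence. Proposition 3.2 now gives a surgery problem with obstruction $\operatorname{sign}(N)/8=0$. Thus $W$ is bordant to an $h$-cobordism, which maps to $[N]$. ∎

## 5. Mapping class groups of 2-connected 7-manifolds

In §5.1 we reduce Theorem 1.5 to the calculation of one bordism group, which we carry out in §§5.2–5.3. The proof is completed in §5.4, and §5.5 contains examples.

### 5.1. The normal 3-type

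For a finitely generated abelian group $A$ and any $t\in A$, let $B_A$ be the homotopy fibre of
$$t\cdot p\colon B\mathrm{Spin}\to K(A,4).$$
This construction is functorial in $(A,t)$. For $(A,t)=(\mathbb Z,1)$ it gives $B\mathrm{String}$. Now let $M$ and $(A,t)$ be as in §1.4.

**Lemma 5.1.** *The kernel of $\Gamma(M)\to\operatorname{Aut}(A)$ is isomorphic to $\{x\in\Omega_8(B_A):\operatorname{sign}x=0\}$. The isomorphism is equivariant for $\Gamma(M)$, acting on the left by conjugation and on the right through $\operatorname{Aut}(A,t)$.*

*Proof.* A spin structure on a cylinder, relative to its ends, amounts to a framing of an arc joining the ends. So $\Gamma(M)$ is the group $\mathcal H_1(M)$ formed over $B\mathrm{Spin}$.

Homotopy classes of lifts of $M$ to $B_A$ correspond to the elements of
$$H^4(B\mathrm{Spin},M;A)=\operatorname{Hom}(A,A)$$
that fix $t$. The lift given by the identity is 4-connected. A diffeomorphism preserves it exactly when it acts trivially on $A$. The space of lifts has trivial fundamental group, because $H^2(M;A)=0$. So the kernel is the group $\mathcal H_1(M)$ formed over $B_A$, and Theorem 1.4 applies.

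Conjugating by $f$ does not change the underlying mapping torus. It composes the lift with the automorphism of $B_A$ induced by $f_*$. ∎

### 5.2. The stable homotopy of $K(A,3)$

Let $x$ be a generator of $H^3(SU(3);\mathbb Z)$, and give $SU(3)$ its left invariant framing. For $a\in A$, let
$$s(a)\in\pi_8^s(K(A,3)_+)$$
be the framed bordism class of $ax\colon SU(3)\to K(A,3)$. Complex conjugation fixes $x$ and changes the framing by a constant matrix of determinant $-1$. Hence $2s(a)=0$, and $s$ extends linearly to a map $I\to\pi^s_8K(A,3)$.

**Lemma 5.2.** *The map $s$ induces a natural isomorphism $I/I^3\cong\pi_8^sK(A,3)$.*

*Proof.* A smash product of three 2-connected spaces is 8-connected. So $A\mapsto\pi_8^sK(A,3)$ is a quadratic functor, and $s$ vanishes on $I^3$.

First suppose that $A$ is free. By (G1), for $4\le i\le8$ we have
$$\pi_i^sK(A,3)=\pi_i\Phi(\Sigma^3HA)=\pi_iD_2(\Sigma^3HA).$$
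The homotopy groups of $\Sigma^3HA\wedge\Sigma^3HA$ in degrees $6,7,8$ are $A\otimes A$, $0$ and $A\otimes A/2$. The involution on the first is $a\otimes b\mapsto-b\otimes a$. The groups $H_r(C_2;\mathbb Z^-)$ are $\mathbb Z/2$ for $r$ even and zero for $r$ odd. The homotopy orbit spectral sequence therefore gives
$$\pi_6=\widetilde\Lambda^2A:=A\otimes A/(a\otimes b+b\otimes a),\qquad\pi_7=0.$$
For $A=\mathbb Z$ it also shows that $\pi_8$ has order 4, and that the group $\pi_8(\Sigma^3H\mathbb Z\wedge\Sigma^3H\mathbb Z)=\mathbb Z/2$ injects into it.

It suffices to check that $s$ is bijective on the second cross-effect at $(\mathbb Z,\mathbb Z)$, and on $\mathbb Z$. Both cross-effects are $\mathbb Z/2$. The map between them is nonzero because $\langle x\,Sq^2x,[SU(3)]\rangle=1$.

For $A=\mathbb Z$, the group $I/I^3$ has basis $y=[1]-[0]$ and $y^2$. By (G2), $s(y^2)$ is the image of the generator of the cross-effect, so it is nonzero. The characteristic number $\iota\,Sq^2\iota$ is $1$ on $s(y)$, and it is $0$ on $s(y^2)=s(2)-s(0)$. So $s$ is injective, and hence bijective.

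For general $A$, choose a simplicial resolution by finitely generated free groups. Since $\Phi(\Sigma^3H-)$ commutes with geometric realisation, there is a spectral sequence whose $E^2$-term consists of the derived functors $L_r\pi_i(A)$.

The functor $\widetilde\Lambda^2$ is an extension of $\Lambda^2$ by $-\otimes\mathbb Z/2$. Both have vanishing derived functors in degrees $r\ge2$. For $\Lambda^2$, this is because a presentation $0\to R\to R'\to A\to0$ yields the complex $\Gamma^2R\to R\otimes R'\to\Lambda^2R'$, whose first map is injective. Together with $\pi_7=0$ on free groups, this gives $\pi_8^sK(A,3)=L_0\pi_8(A)$. Finally, $I/I^3$ preserves reflexive coequalisers, so it too equals its zeroth derived functor. ∎

### 5.3. The bordism group

**Proposition 5.3.** *For every pair $(A,t)$, the kernel of $\Omega_8(B_A)\to\Omega_8^{\mathrm{Spin}}$ is naturally isomorphic to $J(A,t)$.*

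*Proof.* Work over $B\mathrm{Spin}$. Form $E'$ from $E_{B_A}$ by collapsing the fibre of the augmentation to its lowest Postnikov stage, so that $\bar E'=\Sigma^3HA$. The fibre of $E_{B_A}\to E'$ has stalk $\Phi(\Sigma^3HA)$, which is 6-connective. Since $B\mathrm{Spin}$ is 3-connected, Lemma 5.2 gives a natural exact sequence
$$\Omega_9(E')\to I/I^3\to\Omega_8(B_A)\to\Omega_8(E').\tag{5.1}$$

We have $\Omega_i(\bar E')=H_{i-3}(B\mathrm{Spin};A)$. This group is $0$ for $i=8$ and $A/2$ for $i=9$. Therefore $\Omega_8(E')$ injects into $\Omega_8^{\mathrm{Spin}}$, and there is an exact sequence
$$A/2\to\Omega_9(E')\to\Omega_9^{\mathrm{Spin}}\to0.\tag{5.2}$$
It remains to identify the image $N(A,t)$ of the first map in (5.1).

Inversion in $SU(3)$ preserves the orientation, negates $x$, and exchanges the left and right invariant framings. These framings differ by the adjoint representation, which pulls the generator of $H^3(\mathrm{Spin})$ back to $\pm3x$. Choose the sign of $x$ so that inversion identifies the images in $\Omega_8(B_A)$ of $s(a)$ and $s(-3t-a)$. As $[a+4t]\equiv[a]$ modulo $I^3$, we obtain
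$$r(a):=[a]-[t-a]\in N(A,t)\qquad\text{for all }a\in A.$$
We show that these elements span, first in two universal cases.

For $(\mathbb Z,1)$, the kernel of $\Omega_8^{\mathrm{String}}\cong\mathbb Z\oplus\mathbb Z/2\to\Omega_8^{\mathrm{Spin}}$ is $\mathbb Z/2$ [Gi]. So $N$ has order 2, and it is generated by $r(0)\neq0$.

For $A=\mathbb Zt\oplus\mathbb Ze$, (5.2) shows that $\Omega_9(E')$ is generated by the image from $(\mathbb Z,1)$ and the class of $e\in A/2$. So $N$ has order at most 4. The elements $r(0)$ and $r(e)$ are independent: the quadratic function $\binom{e^*}{2}\bmod2$, where $e^*$ is the coordinate along $e$, vanishes on the first but not on the second. They therefore generate $N$.

For arbitrary $(A,t)$, (5.2) shows that $\Omega_9(E')$ is generated by images from these two cases. Hence $N(A,t)$ is spanned by the $r(a)$. ∎

### 5.4. The proof of Theorem 1.5

Let $f\in\mathcal T(M)$, let $M_f$ be its mapping torus, and put $P=\langle p_{M_f}^2,[M_f]\rangle$. The signature of $M_f$ is zero, so $P=224\widehat A(M_f)$ is divisible by 224.

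Consider the Wang sequence
$$0\to H^3(M)\to H^4(M_f)\to G\to0.$$
Since $H_3(M_f)=H_3(M)$, the torsion subgroup of $H^4(M_f)$ maps isomorphically to $T$. Choose a lift $v$ of $\kappa$. Then
$$p_{M_f}=dv+\beta+\tilde\delta,$$
where $\beta$ is torsion and $\tilde\delta\in H^3(M)=\operatorname{Hom}(G/T,\mathbb Z)$. Let $\delta$ be the reduction of $\tilde\delta$ modulo $d$. We fix the conventions for $M_f$ so that the signs below are as written.

An element $a\in A=\pi_4(B\mathrm{Spin},M)$ is a 3-sphere in $M$ with a stable framing. Its image under $f$ is homotopic to it, and such a homotopy closes up to a map $S^3\times S^1\to M_f$. The two framings differ by the value of $p_{M_f}$ on this cycle, which is $\delta(a)$ modulo $d$. Thus
$$f_*a=a+\delta(a)t.$$
In particular, $f\mapsto(\delta,P)$ is a well-defined homomorphism.

Products of classes coming from $H^3(M)$ vanish, so
$$P=d^2v^2+2d\,\tilde\delta(\kappa).$$
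The class $p_{M_f}$ is characteristic and $d$ is even, so $v^2\equiv p_{M_f}v\equiv\tilde\delta(\kappa)\bmod2$. Hence $(\delta,P)\in\mathcal L$.

The kernel of $\mathcal T(M)\to\mathcal L$ consists of the classes that act trivially on $A$ and have $P=0$. Here we use that a class acting trivially on $A$ also acts trivially on cohomology. The group $\Omega_8^{\mathrm{Spin}}$ is detected by the signature and $p^2$. So Lemma 5.1 and Proposition 5.3 identify this kernel, equivariantly, with $J(A,t)$.

For surjectivity we use two results of [CN, §§3.4 and 3.6]. Write $M(\mathbb Z,e)$ for the $S^3$-bundle over $S^4$ with zero Euler class and spin class $e$.

* If $b_3>0$, then $M$ is the connected sum of a rational homology sphere, $M(\mathbb Z,d)$, and $b_3-1$ copies of $M(\mathbb Z,0)=S^3\times S^4$.
* For integers $m\equiv r\bmod2$, a summand $M(\mathbb Z,e)$ supports a cohomologically trivial almost diffeomorphism which changes the stable framing of the fibre by $r$ and has $p^2=e(2r-me)$. It is pseudo-isotopic to a diffeomorphism when this number is divisible by 224.

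Let $(\delta,P)\in\mathcal L$. On the summands with $e=0$, these maps realise any value of $\delta$, with $p^2=0$. If $d\ne0$, lift $\delta(\kappa)$ to an integer $r$ and put $m=(2dr-P)/d^2$. The congruence defining $\mathcal L$ says that $m$ is an integer with $m\equiv r\bmod2$. The corresponding map of $M(\mathbb Z,d)$ realises $\delta(\kappa)$ and $P$. ∎

*Proof of Corollary 1.6.* Write $y_a=[a]-[0]$. Modulo $I^3$ we have $r(a)=y_t+y_a^2+y_ay_t$. By naturality, the image of $\Theta_8=J(\mathbb Z,1)$ is generated by $y_t^2=y_{2t}$.

We have $p\in4G$ exactly when there is a homomorphism $A\to\mathbb Z/4$ with $t\mapsto1$. If there is one, then $y_t^2$ is nonzero, since its image in $J(\mathbb Z/4,1)$ is. If there is none, then $2t\in4A$, and so $y_{2t}\in I^3$. This proves part 1. Part 2 holds because $\mathcal L=0$ when $b_3=0$.

Under the hypothesis of part 3, $M=M'\sharp(S^3\times S^4)$. So $A=A'\oplus\mathbb Ze$ with $t\in A'$. Let $f$ lie over $(e^*,0)\in\mathcal L$. Since $p$ is even, there is a homomorphism $\varphi\colon A\to\mathbb Z/2$ with $\varphi(t)=1$ and $\varphi(e)=0$. The function
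$$Q=\binom{e^*}{2}+e^*\varphi\colon A\to\mathbb Z/2$$
is quadratic and satisfies $Q(t-a)=Q(a)$. It therefore defines a functional on $J(A,t)$.

The commutator of $f$ with $y_e$ is $[e+t]-[e]$, on which $Q$ takes the value 1. The boundary twist of $S^3\times S^4$ is trivial, as one sees by rotating the first factor. So $\omega$ is supported in $M'$ and comes from $J(A',t)$, on which $Q$ vanishes. The commutator is therefore nonzero modulo $\omega$. ∎

### 5.5. Examples

**Example 5.4.** If $G=\mathbb Z^b$, then $A=\mathbb Z/d\oplus\mathbb Z^b$. Counting the monomials of degree at most two in the $y$'s, and the $b+1$ relations, gives
$$\dim_{\mathbb F_2}J(A,t)=\begin{cases}\binom{b+2}{2}&\text{if }d\equiv0\bmod4,\\[2pt]\binom{b+2}{2}-1&\text{if }d\equiv2\bmod4.\end{cases}$$
The manifold with $b=85$ and $d=2$ carries metrics of holonomy $G_2$; see [CN, §5.2]. For it, $\mathcal T(M)$ is a non-abelian extension of $\mathbb Z\oplus(\mathbb Z/2)^{85}$ by $(\mathbb Z/2)^{3740}$.

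**Example 5.5.** For $S^3\times S^4$ we get $J=(\mathbb Z/2)^3$ and $\mathcal L=\mathbb Z$. These match the terms $\Theta_8$, $\pi_4SO(4)$ and $\pi_3SO(5)$ in [Le, Sa]. With $f$ as in the last proof,
$$[f,y_e]=y_e^2,\qquad[f,y_e^2]=y_t^2.$$
So the exotic diffeomorphism of $D^7$ is a double commutator. This agrees with Frank's calculation [Fr] of Milnor's pairing in dimension 8. For this one manifold, non-commutativity can already be extracted from [Fr] and [Le].

**Remark 5.6.** The condition in Corollary 1.6(1) is the same divisibility condition that governs the inertia groups of 3-connected 8-manifolds, by work of Crowley–Nagy and Senger–Zhang; see [Na].
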